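# Pseudo-Anosov entropy and fixed homology, uniformly in the genus and the number of punctures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Agol, Leininger and Margalit showed that the least entropy of a pseudo-Anosov map of a closed genus $g$ surface fixing a $k$-dimensional subspace of homology is comparable to $(k+1)/g$. We determine the order of this minimum for surfaces with $n$ punctures, uniformly in $k$, $g\ge2$ and $n$. The case $k=0$ shows that the Teichmüller systole of moduli space is comparable to $\log(2+n/g)/(g+n)$. For closed surfaces we also improve the best known constant in the lower bound by a factor of more than $100$.

## 1. Introduction

Let $S=S_{g,n}$ be an oriented surface of genus $g$ with $n$ punctures and $\chi(S)<0$. Let $\bar S$ be the closed surface obtained by filling in the punctures. For a pseudo-Anosov $f\in\mathrm{Mod}(S)$, write $\lambda$ for its stretch factor, $h(f)=\log\lambda$ for its entropy, and $M_f$ for its mapping torus.

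Fix a field $\mathbb F$. Let $\kappa(f)$ and $\bar\kappa(f)$ be the dimensions of the subspaces of $H_1(S;\mathbb F)$ and $H_1(\bar S;\mathbb F)$ fixed by $f$. Then $\bar\kappa(f)\le\kappa(f)=b_1(M_f;\mathbb F)-1$. Put
$$L(k,g,n)=\min\{h(f):\kappa(f)\ge k\},\qquad \bar L(k,g,n)=\min\{h(f):\bar\kappa(f)\ge k\}.$$
All constants implied by $\asymp$ and $\lesssim$ are absolute, and $\varphi=(1+\sqrt5)/2$.

### Previous results

**Closed surfaces.** Agol, Leininger and Margalit [ALM] proved
$$0.00031\,\frac{k+1}{2g-2}\le L(k,g,0)\le 12\log 2\,\frac{k+1}{2g-2}.$$
Their lower bound combines the volume–entropy inequality of Kojima and McShane [KM] with a bound on homology in terms of volume. Guzman and Shalen [GS] improved the latter, which raises $0.00031$ to about $0.00063$ (about $0.00067$ under extra hypotheses).

Rudd [Ru] recently improved the volume–entropy constant. No such improvement, combined with [GS], can reach $0.008$: there is a genus two map with $|\chi|h<1.09$, and its mapping torus has volume above $0.94$.

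On the Torelli group, the bound $h>0.197$ of [FLM] was improved to $\lambda>\sqrt2$, for $g\geq 3$, by Lanier and Margalit [LM].

**Punctured surfaces.** Even the order of $l_{g,n}=L(0,g,n)$, whose study was begun by Penner [Pe], was known only in parts of the $(g,n)$-plane.

- Tsai [Ts] found the order $(\log n)/n$ for fixed $g\ge2$, with constants depending on $g$. Yazdi [Y1] made that dependence polynomial.
- Valdivia [Va] found the order $1/g$ along rational rays, and Cooper, Tillmann and Worden [CTW] found it in sectors. The constants depend on the ray or sector.
- Yazdi [Y2] proved $l_{g,n}\asymp1/g$ for $g\ge Cn\log^2n$, and proposed the two-variable problem.

For $4g-4\le k+1\le n\le 2k-4g+6$, Baik, Baik, Kim and Tranchida [BBKT] proved $L(k,g,n)\lesssim(k+1)\log(k+3)/|\chi(S)|$. They asked whether $L(k,g,n)$ has order $(k+1)(\log n)/|\chi(S)|$ for fixed $g$.

### New results

**Theorem A.** *For every field and all $g\ge2$, $n\ge0$,*
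$$\bar L(k,g,n)\asymp\frac{(k+1)\log(2+n/g)}{g+n}\qquad(0\le k\le 2g),$$
$$L(k,g,n)\asymp\frac{k+\log(2+n/g)}{g+n}\qquad(0\le k\le\dim H_1(S_{g,n})).$$

The case $n=0$ is the main theorem of [ALM]. The case $k=0$ determines the order of $l_{g,n}$ for all $g\ge2$ and $n\ge 0$. The second formula answers the question of [BBKT] in the negative.

**Theorem B.** *For every field and every pseudo-Anosov $f\in\mathrm{Mod}(S_{g,n})$,*
$$h(f)\ge\frac{\max\{\kappa(f),1\}\,\log\varphi}{6g-6+2n}.$$
*If $n=0$, one may replace $\kappa(f)$ by $\operatorname{rank}\pi_1(M_f)-1$. In particular,*
$$L(k,g,0)\ge0.16\,\frac{\max\{k,1\}}{2g-2}\ge0.08\,\frac{k+1}{2g-2}.$$

A *prong* at a point of $\bar S$ is a half-leaf of the contracted foliation issuing from that point.

**Theorem C.** *Let $\Sigma\subset\bar S$ be a finite $f$-invariant set containing the punctures and singularities. Let $P$ range over the $f$-orbits of prongs at points of $\Sigma$, and let $m_P$ be the period of $P$. Then*
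$$\prod_P\left(\lambda^{m_P}+\lambda^{-m_P}-2\right)\ge1.$$
*Consequently, every pseudo-Anosov element of the Torelli group of a closed surface has $\lambda\ge\varphi$.*

The product equals $1$ for the monodromy of the figure-eight knot.

We do not improve the upper constant $12\log2$. For the first few values of $k$, bounds that ignore homology, such as those of [Mc, HT], can be better than Theorem B.

Our lower bounds use the edges of Agol's veering triangulation [Ag], in Guéritaud's description by rectangles [Gu], in place of hyperbolic volume. The idea that fixed points of negative index produce a logarithm is Tsai's [Ts]. Varying the fibration of a 3-manifold to produce examples follows [Mc, ALM, Y2].

## 2. Proofs of Theorems B and C

### Edges and marks

Give $\bar S$ the flat structure in which $f$ multiplies horizontal lengths by $\lambda$ and vertical lengths by $\lambda^{-1}$. Prongs are then vertical. Let $\Sigma$ be as in Theorem C. Saddle connections are taken with respect to $\Sigma$. None is horizontal or vertical.

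Let $p(z)$ be the number of prongs at $z$. Since $\sum(p(z)-2)=4g-4$, the total number of prongs at $\Sigma$ is $N=2|\chi(\bar S\setminus\Sigma)|$. Let $\Sigma_0$ be the set of punctures and singularities. There are at most $4g-4+n$ unpunctured singularities, so the number $N_0$ of prongs at $\Sigma_0$ satisfies
$$N_0/2\le6g-6+2n\le3|\chi(S)|.\tag{1}$$

An *edge* is an oriented saddle connection $e$ that is the diagonal of an immersed rectangle $R(e)$, with horizontal and vertical sides, whose interior misses $\Sigma$. The only points of $R(e)$ mapping to $\Sigma$ are then the two ends of $e$. Write $x(e)$, $y(e)$ and $A(e)$ for the width, height and area of $R(e)$. Write $\bar e$ for the reversed edge. The map $f$ preserves areas and signs of slopes. The edges $e$ and $\bar e$ lie in different $f$-orbits, since nontrivial powers of $f$ change heights.

There are finitely many orbits of edges. Indeed, a power of $f$ gives $R(e)$ bounded aspect ratio. Its size is then bounded, because every point is within bounded distance of $\Sigma$.

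One vertical side of $R(e)$ is an initial segment of a prong $\pi(e)$ at the initial point of $e$. Call the far end of this side the *mark* of $e$. The sign of the slope of $e$ determines the side of $\pi(e)$ on which $R(e)$ lies. We use two observations.

- Distinct edges on one prong have distinct marks, because there are no horizontal saddle connections.
- Each side of each prong carries an edge. To see this, grow a square in that quadrant until it meets another point of $\Sigma$.

Let $E$ be an $f$-invariant set of edges. For $e\in E$, let $e^-\in E$ be the edge with the next lower mark on $\pi(e)$, and set $v(e)=y(e)/y(e^-)>1$. On a prong orbit of period $m$ that carries edges of $E$, the product of the $v(e)$, one for each edge orbit, telescopes to $\lambda^m$. Therefore
$$\prod_{e\in E/\langle f\rangle}v(e)\le\lambda^N.\tag{2}$$

The following lemma says that quick recurrence at one end of an edge forces a large gap at the other end.

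**Lemma 2.1.** *Let $e,d$ be edges with $\pi(d)=\pi(\bar e)$ and $y(d)<y(e)$. Put $b=1-y(d)/y(e)$. Let $j\ge1$ and $u=\lambda^j$.*

*(a) If $f^j\pi(e)=\pi(e)$, then $b\ge1/u$.*

*(b) If $f^j\pi(\bar e)=\pi(e)$, then either $b\ge1/u$, or $d$ and $\bar e$ lie on the same side of their prong and $b\le1/(u+1)$.*

*Proof.* Rescale the axes, and reflect if necessary, so that $R(e)=[0,1]^2$ and $e$ runs from $(0,0)$ to $(1,1)$. Coordinates on rectangles overlapping $R(e)$ are obtained by developing. In both cases $f^jR(e)=[0,u]\times[0,1/u]$, and its corner $(u,1/u)$ lies in $\Sigma$. Suppose $b<1/u$.

First let $d$ and $\bar e$ lie on opposite sides, so $R(d)=[1,1+a]\times[b,1]$ with $a>0$. The horizontal ray going right from $(1,b)$ meets $\Sigma$ at distance $a$. It must first cross $f^jR(e)$, so $a>u-1$. The ray going right from $(1,1/u)$ meets $\Sigma$ at distance $u-1$. It must first cross $R(d)$, so $u-1>a$. This is a contradiction.

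Now let them lie on the same side. Then $R(d)=[-a,1]\times[b,1]$ with $a>0$, and $(-a,b)\in\Sigma$.

In case (a), apply $f^{-j}$ to the horizontal segment from $(0,b)$ to $(-a,b)$. The image runs from $(0,ub)$ to $(-a/u,ub)$. Its endpoint is a point of $\Sigma$ in the interior of $R(d)$, a contradiction.

In case (b), $f^j$ is given on $R(e)$ by $(x,y)\mapsto(u(1-x),(1-y)/u)$. It fixes the point
$$(o_1,o_2)=\Big(\frac u{u+1},\frac1{u+1}\Big).$$
Suppose $b>o_2$, and apply $f^{-2j}$ to the horizontal segment from $(o_1,b)$ to $(-a,b)$. The image is a shorter segment going left from $(o_1,b')$, where
$$b'=o_2+u^2(b-o_2)=u^2b-u+1\in(b,1).$$
Again its endpoint is a point of $\Sigma$ in the interior of $R(d)$. Hence $b\le o_2$. ∎

The inequality $b\ge 1/u$ is equivalent to $y(e)/y(d)\ge u/(u-1)$.

### Proof of Theorem C

Let $E$ be the set of all edges. If $\pi(e)$ has period $m$, Lemma 2.1(a) gives $v(\bar e)\ge(1-\lambda^{-m})^{-1}$. Each prong orbit carries at least two edge orbits, one on each side. So (2) gives
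$$\prod_P\lambda^{m_P}=\lambda^N\ge\prod_{e\in E/\langle f\rangle}v(\bar e)\ge\prod_P(1-\lambda^{-m_P})^{-2}.$$
This is the product inequality.

Now let $S$ be closed and let $f$ be in the Torelli group. A fixed point $z$ has index $1-p(z)$ if its prongs are fixed, and index $1$ otherwise. Let $\Sigma_1$ be the set of fixed points of the first kind. The Lefschetz formula gives $\sum_{\Sigma_1}(p-1)\ge2g-2$.

Take $\Sigma=\Sigma_0\cup\Sigma_1$. Points of $\Sigma\setminus\Sigma_1$ have $p\le3(p-2)$, so together they carry at most $12g-12-3\sum_{\Sigma_1}(p-2)$ prongs. If $\lambda<\varphi$, then $\lambda+\lambda^{-1}-2<\lambda^{-3}$. Use this for the fixed prongs, and bound every other factor by $\lambda^{m_P}$. The product is then strictly less than
$$\lambda^{12g-12-6\sum_{\Sigma_1}(p-1)}\le1,$$
a contradiction. ∎

### A sparse generating set

For a path $\alpha$, let $X(\alpha)=\int_\alpha|dx|$ and $Y(\alpha)=\int_\alpha|dy|$. Homotopies are in $\bar S$, relative to endpoints.

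**Lemma 2.2.** *A path $\alpha$ with endpoints in $\Sigma$ is homotopic to a concatenation of edges $e$ with $x(e)\le X(\alpha)$ and $y(e)\le Y(\alpha)$.*

*Proof.* Tighten $\alpha$ to a geodesic in the completed universal cover of $\bar S\setminus\Sigma$. Flat geodesics minimize both transverse measures, so it suffices to treat a saddle connection $\sigma$.

If $\sigma$ is not an edge, take a maximal subsegment that is the diagonal of a rectangle with interior missing $\Sigma$. By maximality, the boundary of this rectangle contains a point $z\in\Sigma$ other than the ends of the diagonal. Rerouting the subsegment through $z$ changes neither $X$, nor $Y$, nor the homotopy class. It splits $\sigma$ into two paths with smaller $X+Y$. Tighten these and use induction on $X+Y$, whose values on saddle connections form a discrete set. ∎

List the orbits of unoriented edges in order of nondecreasing area. *Keep* an orbit if its edges are not homotopic to concatenations of edges from earlier orbits. By Lemma 2.2, every path with endpoints in $\Sigma$ is homotopic to a concatenation of kept edges.

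Let $w\ge1$ be the number of kept orbits. From now on $E$ is the set of kept edges, with both orientations, so $|E/\langle f\rangle|=2w$.

**Lemma 2.3.** *If $e$ and $e^-$ lie in different unoriented orbits, then $v(e)\ge\varphi$. If they also lie on the same side of their prong, then $v(e)>2$.*

*Proof.* Put $d=e^-$, $v=v(e)$ and $A=\max\{A(d),A(e)\}$. The path $\bar d\,e$ is homotopic to a path $\alpha$ that runs horizontally to the prong, vertically along it, and horizontally to the end of $e$. We have
$$X(\alpha)Y(\alpha)=(x(d)+x(e))(y(e)-y(d))=(v-1)A(d)+(1-v^{-1})A(e)\le(v-v^{-1})A.$$
If $X(\alpha)Y(\alpha)<A$, Lemma 2.2 expresses the later of $d$ and $e$ by edges from earlier orbits. That orbit would not have been kept. Hence $v-v^{-1}\ge1$, that is, $v\ge\varphi$.

If $d$ and $e$ lie on the same side, then $x(d)>x(e)$, and we can take $X(\alpha)=x(d)-x(e)$. Then $A\le X(\alpha)Y(\alpha)<(v-1)A$. ∎

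**Lemma 2.4.** *Every $e\in E$ satisfies $v(e)v(\bar e)\ge\varphi^2$.*

*Proof.* By symmetry we may assume $u:=v(e)<\varphi$. By Lemma 2.3, $e^-$ is $f^je$ or $f^j\bar e$, where $u=\lambda^j$.

If $e^-=f^je$, Lemma 2.1(a) gives $v(e)v(\bar e)\ge u^2/(u-1)\ge4$. This step does not use $u<\varphi$.

Suppose $e^-=f^j\bar e$, and let $d=(\bar e)^-$. There are three cases.

- *$d$ is in the orbit of $\bar e$.* The previous step applies to $\bar e$.
- *$d$ is in the orbit of $e$.* Then $(e^-)^-=f^jd=f^me$, where $\lambda^m=U:=v(e)v(\bar e)$. So $f^m$ fixes both $\pi(e)$ and $\pi(\bar e)$. Applying Lemma 2.1(a) at both ends gives $U\ge(U/(U-1))^2$. Hence $U\ge\varphi^2$.
- *$d$ is in a different unoriented orbit.* If $d$ and $\bar e$ lie on the same side, Lemma 2.3 gives $b=1-1/v(\bar e)>1/2$. So the second alternative in Lemma 2.1(b) cannot occur. Thus $v(e)v(\bar e)\ge u^2/(u-1)\ge4$. ∎

### Proof of Theorem B

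Take $\Sigma=\Sigma_0$. By (2) and Lemma 2.4, $\varphi^{2w}\le\lambda^{N_0}$. By (1),
$$w\log\varphi\le(6g-6+2n)\,h(f).$$

The kept edges span $H_1(\bar S,\Sigma;\mathbb F)$. So the cokernel of $f_*-1$ on this space has dimension at most $w$, and so does its kernel. The space is equivariantly isomorphic to $H^1(\bar S\setminus\Sigma;\mathbb F)$, which contains $H^1(S;\mathbb F)$. Hence $\kappa(f)\le w$.

If $n=0$, form a graph from the closed orbits of the suspension flow through $\Sigma$ by attaching one edge from each kept orbit. This graph has Euler characteristic $-w$ and maps to $M_f$. Every kept edge is homotopic in $M_f$ to a path in the graph. It follows that the graph is connected and that its fundamental group surjects onto $\pi_1(M_f)$. Hence $\operatorname{rank}\pi_1(M_f)\le w+1$. ∎

## 3. The lower bounds in Theorem A

Write $h=h(f)$.

**Lemma 3.1.** *If $f$ has at least $Q$ orbits of prongs of period at most $T$, based at singular or regular points, then*
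$$Q\log\frac1{2\sinh(Th/2)}\le3|\chi(S)|\,h.$$

*Proof.* We may assume $2\sinh(Th/2)<1$. Let $\Sigma$ consist of $\Sigma_0$ and the base points of these prongs. Theorem C says that $\prod_P2\sinh(m_Ph/2)\ge1$.

The two prongs at a regular point have the same period, so every factor coming from $\Sigma\setminus\Sigma_0$ is less than $1$. Every factor coming from $\Sigma_0$ is at most $e^{m_Ph/2}$. Thus $1\le(2\sinh(Th/2))^Qe^{N_0h/2}$. Now apply (1). ∎

Let $g\ge2$, let $\bar f$ be the extension of the pseudo-Anosov homeomorphism to $\bar S$, and put
$$\beta=\bar\kappa(f)+1=b_1(M_{\bar f}),\qquad y=gh/\beta,\qquad \Lambda=2+n/g.$$
Betti numbers in this section are over $\mathbb F$. We must prove $y\gtrsim(\log\Lambda)/\Lambda$. We may assume that $y$ is below a small absolute constant, and in particular that $y<1/104$.

**Step 1: periodic pieces carry much of the homology.** Cut $\bar S$ along the canonical reduction system of the mapping class of $\bar f$. Choose one component $Y_j$ from each orbit of components. Let $t_j$ be its period, and let $M_j$ be the mapping torus of the first return map. Then $\sum t_j|\chi(Y_j)|=2g-2$.

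The manifold $M_{\bar f}$ is obtained from the $M_j$ by gluing boundary tori, either in pairs or to themselves by a free involution. Each gluing raises $b_1$ by at most one, and $M_j$ has at most $b_1(M_j)$ boundary tori. Hence $\beta\le2\sum b_1(M_j)$.

Suppose the return map on $Y_j$ is pseudo-Anosov. Its entropy is at most $t_jh$, since entropy is the growth rate on the fundamental group [FLP, Exposé 10] and $\pi_1\bar S$ is a quotient of $\pi_1S$. Theorem B gives $b_1(M_j)\le13\,t_j|\chi(Y_j)|h$. So the Betti numbers of these pieces sum to at most $26gh$.

Suppose instead that the return map has finite order $d_j$. Put $D_j=t_jd_j$ and $x_j=|\chi(Y_j)|/d_j$. The quotient orbifold has Euler characteristic $-x_j$, so $x_j\ge1/42$. Twice its genus plus its number of punctures and cone points is at most $2x_j+4$. Since $M_j$ is Seifert fibred over it, $b_1(M_j)\le2x_j+5\le212x_j$.

Thus $\beta\le52gh+424\sum x_j$, with the sum over periodic pieces. As $y<1/104$,
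$$\sum x_j\ge\beta/848,\qquad\sum D_jx_j\le2g.$$
Put $T=3392\,g/\beta$. The pieces with $D_j>T$ contribute at most $2g/T=\beta/1696$ to the first sum. Therefore
$$\sum_{D_j\le T}x_j\ge\beta/1696.\tag{3}$$

**Step 2: periodic pieces force periodic prongs.** Let $Y$ be any of the $t_j$ components in a periodic orbit. There is a lift $\tau_Y$ of $\bar f^{D_j}$ to the universal cover of $\bar S$ that commutes with $\pi_1Y$.

The reduction system is canonical, so across each boundary curve of $Y$ there is a pseudo-Anosov piece or a nontrivial twist. Consequently, the deck transformations commuting with any given nonzero power of $\tau_Y$ are exactly those in $\pi_1Y$. This is the standard description of the centralizer of a power of the fibre in a Seifert piece of the JSJ decomposition.

We use the index inequality of Jiang, Wang and Zhang [JWZ] (see also [JG]). It says that the fixed point class of a lift, whether empty or not, has index at most the Euler characteristic of the group of deck transformations commuting with that lift.

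So the class of $\tau_Y$ has index at most $\chi(Y)$. The index of a fixed point of $\bar f^{D_j}$ is one minus its number of fixed prongs. Hence the points of this class carry at least $|\chi(Y)|$ prongs of period at most $D_j$.

The classes of different components $Y,Y'$ are disjoint. Otherwise, after conjugation, $\tau_Y$ and $\tau_{Y'}$ would fix a common point and so have a common nonzero power. Then $\pi_1Y$ and $\pi_1Y'$ would be conjugate, which forces $Y=Y'$.

Count each prong with weight the reciprocal of its period. By (3), the number of prong orbits of period at most $T$ is at least
$$\sum_{D_j\le T}\frac{t_j|\chi(Y_j)|}{D_j}=\sum_{D_j\le T}x_j\ge\frac\beta{1696}.$$

**Step 3: conclusion.** We have $Th=3392y$ with $y$ small. Lemma 3.1 gives $\beta\log(1/y)\lesssim(g+n)h$, that is, $\log(1/y)\lesssim\Lambda y$.

If $y\le\Lambda^{-1/2}$, this yields $y\gtrsim(\log\Lambda)/\Lambda$. If $y>\Lambda^{-1/2}$, the same conclusion is immediate. This proves the lower bound for $\bar L$.

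The lower bound for $L$ follows by averaging the case $k=0$ with Theorem B. ∎

## 4. A family of fibrations

Fix $K\ge1$ and $s\in\{3,4\}$. Choose integers $r\ge1$, and $a_i\ge1$, $m_i\ge0$ for $i\in\mathbb Z/2K$. Put
$$c_i=\gcd(a_i,m_i),\qquad \nu=sr+2\sum m_i.$$
Thus $c_i=a_i$ when $m_i=0$. Assume that
$$a_i\mid a_{i+1}-a_{i-1}\ \text{ for all }i,\qquad c_i=1\ \text{ for some }i.\tag{4}$$

**Proposition 4.1.** *There is a pseudo-Anosov map on a surface of genus $1+\sum(a_i-c_i)$ whose punctures consist of two orbits of size $c_i$ for each $i$, together with $s$ further orbits of total size $\nu$. Its entropy satisfies*
$$h\lesssim\frac1r\sum_{i}\log\Big(2+\frac r{Ka_i}\Big).\tag{5}$$

*Proof.* **The manifold.** Let $\mathbb T=\mathbb R^3/(\mathbb Z\times\mathbb Z\times2K\mathbb Z)$. Put $(\theta_i,\eta_i)=(x,y)$ for odd $i$, and $(\theta_i,\eta_i)=(y,x)$ for even $i$. Consider the annuli
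$$R_i=\{z=i,\ 0\le\eta_i\le\tfrac12\}.$$
The two boundary circles of $R_i$ are the *horizontal rods of level $i$*.

The *vertical rods* are the $z$-circles over a set $Z$ of $s$ points of the $xy$-torus. These points are $(\frac14,\frac14)$, $(\frac14,\frac34)$, $(\frac34,\frac14)$, and also $(\frac34,\frac34)$ if $s=4$. Each $R_i$ meets exactly two vertical rods.

Let $\delta=1/100$. Remove the open $\delta$-tubes about the horizontal rods from $\mathbb T$ to get $U$. Remove also those about the vertical rods to get $W\subset U$.

Hui [Hui, Theorem 3.1] proved that the complement of finitely many disjoint closed geodesics in a flat 3-torus is hyperbolic under two conditions. Three of the geodesics must have independent directions, and no two parallel ones may be isotopic by a straight translation missing the others.

The first condition holds here. For the second, project along any coordinate direction. The rods in that direction become points, the other rods become a grid, and the points lie in different cells of the grid. So the interior of $W$ is hyperbolic.

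**The fibration.** Let $\rho\ge0$ be a bump function of integral one, supported within $\delta/2$ of $0$. Define
$$\alpha_i=\rho(\theta_i)\,d\theta_i\ \text{ on }\{|z-i|<1\},\qquad \beta_i=\rho(z-i)\,dz\ \text{ on }\{0<\eta_i<\tfrac12\},$$
and extend both by zero. Their discontinuities lie inside the removed tubes, so they are smooth closed forms on $U$ with integral periods. Set
$$\omega=\tfrac12(dx+dy)+\sum(a_i-\tfrac12)\alpha_i+\sum m_i\beta_i+\frac r{2K}\,dz.$$
Since $\sum\alpha_i$ is cohomologous to $dx+dy$, the class of $\omega$ is integral. Each summand is nonnegative on $\partial_x,\partial_y,\partial_z$, and $\omega$ is positive on all three.

On the slab $|z-i|\le\frac12$, define
$$V=\psi\,\partial_z+(1-\psi)\,\partial_{\theta_i}.$$
Here $\psi\in[0,1]$ is a fixed smooth function of the distance to the rods of level $i$. It vanishes at distance $\delta$, is positive beyond that, and equals $1$ from distance $2\delta$ on. The field $V$ is smooth and tangent to $\partial W$, and $\omega(V)>0$. So $\omega$ defines fibrations of $U$ and $W$ over $\mathbb R/\mathbb Z$, and the monodromy is the return map of $V$.

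On a horizontal boundary torus of level $i$, the longitude has period $a_i$. The meridian has period $\pm m_i$ or $\pm m_i\pm(a_{i+1}-a_{i-1})$. By (4), the fibre meets this torus in $c_i$ circles. Since some $c_i=1$, the class is primitive and the fibre is connected.

On the vertical boundary tori the meridians have period $0$, and the periods of the longitudes sum to $\nu$. This gives the stated punctures.

Each slab of $U$ is a four-holed sphere times the $\theta_i$-circle. The fibre of $U$ is transverse to these circles, so in this slab it covers the four-holed sphere with degree $a_i$. The fibre therefore has Euler characteristic $-2\sum a_i$ and $2\sum c_i$ boundary circles. This gives the genus. The monodromy of $W$ is pseudo-Anosov because $W$ is hyperbolic.

**The entropy.** We use a standard fact of Nielsen theory [JG]. Distinct regular periodic orbits of a pseudo-Anosov map give distinct free homotopy classes in the mapping torus, and each such class contains a closed orbit of the suspension of any isotopic homeomorphism.

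The number of periodic orbits grows at exponential rate $h$. Hence the series $\sum_\gamma e^{-\sigma\omega(\gamma)}$ diverges for $0<\sigma<h$. Here $\gamma$ ranges over the free homotopy classes in $W$ of closed orbits of $V$, including multiples. The orbits on the horizontal boundary tori contribute a convergent sum.

Every other closed orbit has $\dot z>0$ and winds $\ell\ge1$ times in the $z$-direction. Cut it at the levels $z\in\frac12+\mathbb Z$ into $2K\ell$ *passages*. Join each cut point to the point $x=y=0$ of its level by a path of bounded length in that level.

Suppose that $\theta_i$ increases by an amount in $[j,j+1)$ along a passage through slab $i$, where $j\geq 0$ is an integer. Then the integral of $\omega$ over the passage is at least $ja_i+r/(2K)$.

The passage is either a vertical segment or lies in an annulus $\{\eta_i=\text{const},\ |z-i|\le\frac12\}$ contained in $W$. So it is homotopic to $j$ turns around the $\theta_i$-circle followed by a path of length at most $2$. The slabs have finitely many isometry types, independent of all parameters. Hence there is an absolute constant $B$ such that, for each $i$ and $j$, the passages with their joining paths fall into at most $B$ homotopy classes.

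These orbits therefore contribute at most
$$\sum_{\ell\ge1}\Big(e^{-\sigma r}\prod_i\frac B{1-e^{-\sigma a_i}}\Big)^{\ell}.$$
Since this diverges for all $0<\sigma<h$,
$$hr\le\sum_i\log\frac B{1-e^{-ha_i}}\le\sum_i\log\Big(B+\frac B{ha_i}\Big).$$
If $hr\le K$, then (5) is clear. Otherwise $1/h<r/K$, and (5) follows from this inequality. ∎

We next pass to branched covers. Lifting preserves entropy. A branch point has at least two prongs upstairs, so it need not be a puncture. Conversely, any periodic orbit may be punctured without changing $h$ or $\bar\kappa$.

**Proposition 4.2.** *Let $J$ be a nonempty set of levels such that $a_i/c_i$ is odd for all $i\in J$.*

*(a) There is a pseudo-Anosov map satisfying (5) and $\bar\kappa\ge|J|-1$ on the surface of genus*
$$g_1=1+2\sum_i(a_i-c_i)+\sum_{i\in J}c_i$$
*with $2\nu+4\sum_{i\notin J}c_i$ punctures. For each $i\in J$ it has two further, unpunctured, periodic orbits of size $c_i$.*

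*(b) Suppose $s=4$ and $J$ contains all levels. Then there is a pseudo-Anosov map satisfying (5) and $\bar\kappa\ge2K-1$ on the closed surface of genus $1+3(g_1-1)+2\nu$. For each $i$ it has six periodic orbits of size $c_i$.*

*In each part, the listed orbits are distinct.*

*Proof.* The dimension of the fixed subspace over any field is at least its dimension over $\mathbb Q$. So we work over $\mathbb Q$.

(a) Let $\tilde U\to U$ be the double cover defined by mod $2$ intersection with $\bigcup_{i\in J}R_i$. A boundary circle of the fibre at level $i$ winds $a_i/c_i$ times in the meridian direction. So the cover of capped fibres is connected, and is branched exactly at the punctures of the levels in $J$. Riemann–Hurwitz gives the genus, and the counts of punctures and orbits follow.

For $i\in J$, the annulus $R_i\cap U$ has two lifts $R_i^\pm$. Let $\xi_i\in H^1(\tilde U)$ be dual to $R_i^+-R_i^-$. The deck involution negates $\xi_i$, and acts by a translation on each boundary torus of level $i$. So $\xi_i$ vanishes on all of $\partial\tilde U$, and extends to the mapping torus of the capped fibre.

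For distinct $i,i'\in J$, there is a loop in $U$ crossing $R_i$ and $R_{i'}$ once each and missing the other annuli. It lifts to a loop on which $\xi_i$ and $\xi_{i'}$ are $\pm1$ and the other $\xi$'s vanish. Hence the $\xi_i$ span a space of dimension at least $|J|-1$. The fibration class is invariant under the involution, so it is independent of them. Thus $\bar\kappa+1\ge|J|$.

(b) There is a homomorphism $H_1(T^2\setminus Z)\to\mathbb Z/3$ that sends the loops about the four points to $\pm1$ in a checkerboard pattern, and kills the four circles $x\in\{0,\frac12\}$, $y\in\{0,\frac12\}$. Pull it back to the double cover of $W$. It is trivial on the horizontal boundary tori and nontrivial on the vertical meridians.

So the map in (a) lifts to a triple cover, fully branched at its $2\nu$ punctures, in which each listed orbit lifts to three orbits of the same size. All punctures may now be filled. Riemann–Hurwitz gives the genus. Pullback on rational cohomology is injective, so $\bar\kappa$ does not decrease. ∎

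## 5. The upper bounds in Theorem A

We need one more family, in the spirit of [FLM].

**Lemma 5.1.** *For all $g\ge2$ and $n\ge0$, some pseudo-Anosov map of $S_{g,n}$ acts trivially on $H_1(S_{g,n};\mathbb Z)$ and has $h\lesssim1$.*

*Proof.* Suppose two multicurves $A,B$ fill, and each curve of either meets the other multicurve at most $D$ times. By Thurston's construction [Th], $T_AT_B^{-1}$ is pseudo-Anosov with $\lambda\le D^2+2$. If all the curves separate, it acts trivially on homology. So it suffices to find such a pair with $D$ bounded.

*Suppose $n<12g$.* In the closed genus two surface, let $\alpha$ bound a one-holed torus. Let $\xi$ be a primitive integral cohomology class vanishing on that torus. Let $\alpha'$ be the image of $\alpha$ under a fixed high power of a pseudo-Anosov Torelli element, so that $\alpha,\alpha'$ fill and $D=i(\alpha,\alpha')\ge26$.

Let $A,B$ be their preimages in the $(g-1)$-fold cyclic cover defined by $\xi$. Each component maps homeomorphically and bounds a one-holed torus. There are $(g-1)(D-2)\ge12g$ complementary discs. Puncture $n$ of them.

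*Suppose $n\ge12g$.* Take a trivalent graph in the closed surface whose complement is a disc. It has $6g-3$ edges. Subdivide each edge into an even number of edges, to get a bipartite graph with $2\lfloor n/2\rfloor$ edges. Puncture the midpoint of each edge. If $n$ is odd, also puncture the complementary disc.

About each vertex take a thin disc containing the adjacent half-edges and their midpoints. The boundaries of these discs, sorted by the colour of the vertex, form multicurves $A$ and $B$. They fill, all their bigons are punctured, and $D\le6$. ∎

Fix $\varepsilon=10^{-5}$. In each construction below, condition (4) and the parity hypothesis of Proposition 4.2, where it is used, are immediate from the choices.

### The bound for $\bar L$

**Case 1: $k+1>\varepsilon g$ and $n<100g$.** The required bound is $h\lesssim1$, so Lemma 5.1 applies.

**Case 2: $k+1>\varepsilon g$ and $n\ge100g$.** Choose $K\in\{g-1,g\}$ not divisible by $3$. Take $s=3$ and all $m_i=0$. Put $a_i=1$ for odd $i$, and $a_i=q\in\{1,2,3\}$ for even $i$. Let $J$ consist of $g-1$ odd levels.

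Proposition 4.2(a) gives genus $g$ and $6r+4Kq+4(K-g+1)$ punctures. Choose $q$ and $r$ so that this number equals $2\lfloor n/2\rfloor$. Then $r\asymp n$. If $n$ is odd, puncture one fixed branch point. By (5), $h\lesssim(g/n)\log(2+n/g)$.

All meridians have period zero. So the mapping torus of the closed surface is the double cover of $\mathbb T$ branched over the $2g-2$ rods with level in $J$, all of which run in the $x$-direction. This cover is pulled back from the $yz$-torus, so it is $S^1\times S_{g,0}$. Hence $\bar\kappa=2g$.

In Cases 3 and 4 we have $k+1\le\varepsilon g$. Set $K=2k+3\le3\varepsilon g$, and let $J$ contain all levels, so that $\bar\kappa\ge k$. For odd $i$, take $a_i=p$ and $m_i=0$. For even $i$, take $a_i=q$ odd and $m_i$ a positive divisor of $q$. Put $M=\sum m_i$. Then
$$g_1-1=Kp+2Kq-M.$$

**Case 3: $k+1\le\varepsilon g$ and $n\ge g/100$.** Take $s=3$, and let $q$ be an odd multiple of $3$ in $[g/(8K),\,g/(4K)]$. Give $t$ of the even levels $m_i=3$ and the others $m_i=1$, where $0\le t<K$.

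Since $K$ is odd, $M=K+2t$ runs through all residues modulo $K$. So we can choose $t$ and $p$ with $g_1=g$. Then $p\ge g/(2K)$.

Proposition 4.2(a) gives $6r+4M$ punctures. Its unpunctured orbits have unions of every size from $0$ to $5$. So we obtain exactly $n$ punctures, with $r\asymp n$. By (5), $h\lesssim(K/n)\log(2+n/g)$.

**Case 4: $k+1\le\varepsilon g$ and $n<g/100$.** Take $s=4$ and put $d=g/(30K)$. Let $t$ be the largest odd integer at most $\max\{1,n/(k+1)\}$. Then $t\le d$, so there is an odd multiple $q$ of $t$ in $[d,3d]$. Give $k+1$ of the even levels $m_i=t$, and the other $k+2$ even levels $m_i=1$.

The closed surface in Proposition 4.2(b) has genus
$$1+3Kp+6Kq+M+8r.$$
Since $3K$ is odd, there are integers $p\in[d,d+8)$ and $r$ that make this equal to $g$. We have $3Kp\le0.1g+24K$ and $6Kq+M\le0.7g$. So $0.1g\le8r\le g$, and (5) gives $h\lesssim K/g$.

It remains to find an invariant set of size $n$ to puncture. The levels with $m_i=1$ supply $6(k+2)$ fixed points, which suffice if $n<k+1$. Otherwise take $k+1$ orbits of size $t$ from the other even levels, together with $n-(k+1)t<2(k+1)$ of these fixed points.

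This proves the upper bound for $\bar L$.

### The bound for $L$

If $k+1>\varepsilon(g+n)$, use Lemma 5.1. If $k+1\le\varepsilon(g+n)$ and $n\le g$, then $k\le 2g$ and $L\le\bar L\lesssim(k+1)/g$.

There remains the case $n>g$ and $k+1\le2\varepsilon n$. Apply Proposition 4.1 with $K=k+2$ and $s=3$. Choose $q\in[n/(40K),\,n/(20K)]$ not divisible by $3$, and take:

- $a_1=g$ and $m_1=1$;
- $m_i=0$ for all $i\ne1$;
- $a_i=q$ for even $i$;
- $a_i\in[q,4q)$ with $a_i\equiv g\pmod q$ for odd $i\ne1$.

The genus is $g$, and the number of punctures is
$$4+2\sum_{i\ne1}a_i+3r.$$
The three choices for $a_3$ represent all residues modulo $3$, and $\sum_{i\ne1}a_i\le n/4$. So we can make this number equal to $n$, with $r\asymp n$.

The mapping torus has $4K+3$ cusps, so $\kappa\ge4K+2\ge k$. In (5), the term $i=1$ is $\lesssim\log(2+n/g)$, and each other term is bounded. Therefore
$$h\lesssim\frac{K+\log(2+n/g)}n\asymp\frac{k+\log(2+n/g)}{g+n}.$$
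This completes the proof of Theorem A. ∎

## References

- [Ag] I. Agol, *Ideal triangulations of pseudo-Anosov mapping tori*, Contemp. Math. 560 (2011).
- [ALM] I. Agol, C. Leininger, D. Margalit, *Pseudo-Anosov stretch factors and homology of mapping tori*, J. London Math. Soc. 93 (2016); arXiv:1409.6983.
- [BBKT] H. Baik, J. Baik, C. Kim, P. Tranchida, *Topological entropy of pseudo-Anosov maps on punctured surfaces vs. homology of mapping tori*, arXiv:2201.01007.
- [CTW] D. Cooper, S. Tillmann, W. Worden, *The Thurston norm via spun-normal immersions*, 2021.
- [FLM] B. Farb, C. Leininger, D. Margalit, *The lower central series and pseudo-Anosov dilatations*, Amer. J. Math. 130 (2008).
- [FLP] A. Fathi, F. Laudenbach, V. Poénaru, *Travaux de Thurston sur les surfaces*, Astérisque 66–67 (1979).
- [GS] R. Guzman, P. Shalen, *The ratio of homology rank to hyperbolic volume, I and II*, arXiv:2110.14847, arXiv:2207.00040.
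- [Gu] F. Guéritaud, *Veering triangulations and Cannon–Thurston maps*, J. Topol. 9 (2016).
- [HT] E. Hironaka, C. C. Tsang, *Standardly embedded train tracks and pseudo-Anosov maps with minimum expansion factor*, Groups Geom. Dyn.
- [Hui] C. O. Y. Hui, *A geometric classification of rod complements in the 3-torus*, arXiv:2307.06317.
- [JG] B. Jiang, J. Guo, *Fixed points of surface diffeomorphisms*, Pacific J. Math. 160 (1993).
- [JWZ] B. Jiang, S. Wang, Q. Zhang, *Bounds for fixed points and fixed subgroups on surfaces and graphs*, Algebr. Geom. Topol. 11 (2011), 2297–2318.
- [KM] S. Kojima, G. McShane, *Normalized entropy versus volume for pseudo-Anosovs*, Geom. Topol. 22 (2018).
- [LM] J. Lanier, D. Margalit, *Normal generators for mapping class groups are abundant*, arXiv:1805.03666.
- [Mc] C. McMullen, *Polynomial invariants for fibered 3-manifolds and Teichmüller geodesics for foliations*, Ann. Sci. École Norm. Sup. 33 (2000).
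- [Pe] R. Penner, *Bounds on least dilatations*, Proc. Amer. Math. Soc. 113 (1991), 443–450.
- [Ru] C. G. Rudd, *Scalar curvature, volume, and Weil–Petersson translation length*, arXiv:2610.21885.
- [Th] W. Thurston, *On the geometry and dynamics of diffeomorphisms of surfaces*, Bull. Amer. Math. Soc. 19 (1988), 417–431.
- [Ts] C.-Y. Tsai, *The asymptotic behavior of least pseudo-Anosov dilatations*, Geom. Topol. 13 (2009), 2253–2278.
- [Va] A. Valdivia, *Sequences of pseudo-Anosov mapping classes and their asymptotic behavior*, arXiv:1006.4409.
- [Y1] M. Yazdi, *Lower bound for dilatations*, arXiv:1610.04278.
- [Y2] M. Yazdi, *Pseudo-Anosov maps with small stretch factors on punctured surfaces*, Algebr. Geom. Topol. 20 (2020), 2095–2128.
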